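\documentclass[aps,pre,onecolumn]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\cJ}{\mathcal J}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Hypersolitons on Dark Soliton Chains of Any Length:\\[1.0ex]
A Toda Reduction Valid for All Times}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Perturbation theory and simulations indicate that a chain of dark solitons of the
nonlinear Schr\"odinger equation behaves as a Toda lattice, and therefore carries
compression pulses called hypersolitons. We prove such a reduction, with errors
that depend neither on time nor on the number of solitons. Given any finite or
infinite sequence of positions with gaps at least $\ln(1/\eps)$, and any
velocities of size at most $\eps\ll1$, we construct an exact solution whose
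solitons start with these data and form a chain forever. Their centers satisfy
the Toda equations up to a residual of order $\eps^4\ln(1/\eps)$. We compute the
leading term of the residual and show that this order is attained. The errors do
not accumulate in the spectrum: the Toda Lax operator stays orthogonally
equivalent to its initial value, up to $O(\eps^3\ln(1/\eps))$, for all times.
As a consequence, the Lax eigenvalues of hypersolitons persist forever, with
localized eigenvectors, through collisions and in the presence of non-decaying
disorder in the chain. On a ring or between hard walls, the chain stays near a
Toda invariant torus for all times.
\end{abstract}

\maketitle

\section{Introduction}

Dark solitons are among the best studied nonlinear excitations of elongated
Bose-Einstein condensates with repulsive interactions. They have been created
and made to collide in the laboratory \cite{Burger,Weller}; see Ref.~\cite{DJF}
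for a review. Without a longitudinal trap, and with the background density scaled
to one, the condensate is described by the Gross-Pitaevskii (GP) equation
\begin{equation}
i\,u_t=-\tfrac12u_{xx}+(|u|^2-1)\,u .
\label{GP}
\end{equation}
Its dark soliton (DS) of velocity $v\in(-1,1)$ is
$u=\sqrt{1-v^2}\,\tanh[\sqrt{1-v^2}\,(x-vt)]+iv$. Slow, distant DSs repel each
other through their exponential tails. Formally, their positions then obey the
Toda lattice \cite{Toda,DJF,Theocharis}
\begin{equation}
\ddot\xi_n=8e^{-2(\xi_n-\xi_{n-1})}-8e^{-2(\xi_{n+1}-\xi_n)} .
\label{TL}
\end{equation}
Formal lattice models for soliton trains go back at least to Ref.~\cite{GP77},
and were developed for bright solitons in Refs.~\cite{Gerdjikov,Novoa}.
Ma, Navarro and Carretero-Gonz\'alez \cite{MNC} used the solitons of
Eq.~(\ref{TL}) to launch compression waves on DS chains, and named them
\emph{hypersolitons}. In their simulations, on rings of about a dozen DSs, these
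waves collided elastically and survived strong random perturbations of the DS
positions and velocities. No error estimate for the reduction was given.

Exact and rigorous results cover several neighboring situations. Finite chains
with distinct, nonzero, ordered velocities are stable \cite{BGS}, and
multi-solitons are asymptotically stable \cite{CJ}. These theorems fix the number
of solitons and describe solitons that move apart. The equidistant chain is stable
under perturbations whose period is a multiple of its own \cite{GaPe}. Solitons
riding on an exactly periodic chain are known in closed form
\cite{Takahashi,ShiFeng}. Solutions with infinitely many DSs have been built from
prescribed spectral bands, and their asymptotics have been computed \cite{BWYZ};
see also Ref.~\cite{RZ} on reflectionless Dirac potentials. In these constructions
the input is spectral, and one cannot freely choose where each soliton is and how
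fast it moves.

Here we prescribe the position and velocity of every soliton, in a chain that may
be infinite and disordered. We then justify Eq.~(\ref{TL}), and the conservation
of its Lax spectrum, uniformly in space and time. We know of no earlier result of
this kind for DS chains. Two ideas are borrowed. Following Ruijsenaars and
Schneider \cite{RS,Ruij}, we locate the solitons through the eigenvalues of the
matrix in the multi-soliton formula. (For a fixed number of particles, it is known
that particle systems of their type have Toda limits \cite{RuijToda}. A recent
notion of soliton position for Korteweg-de Vries gases is in Ref.~\cite{Doyon}.)
Following Marchenko \cite{Marchenko}, we obtain infinite chains as locally uniform
limits of finite ones. The new steps are the estimates that do not depend on the
number of solitons, the solution of the inverse problem for their trajectories,
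and the comparison of Lax operators in Lemma~\ref{lem:lax}.

Section~\ref{sec:reduc} states and proves the reduction. Section~\ref{sec:TL}
applies it to hypersolitons on the line, on a ring and in a box.
Section~\ref{sec:conclu} summarizes the results and their limits.

\section{Dynamical reduction for soliton chains}
\label{sec:reduc}

\subsection{The reduction theorem}

Let $I\subset\mathbb Z$ be a finite or infinite set of consecutive integers. For
ordered trajectories $\xi_n(t)$, $n\in I$, put
\[
r_n=\xi_{n+1}-\xi_n,\qquad \alpha_n=2e^{-r_n},\qquad
h_n=\dot\xi_n^2+\alpha_{n-1}^2+\alpha_n^2 .
\]
Terms that refer to a missing neighbor are omitted. Flaschka's Lax operator
\cite{Flaschka} is the symmetric tridiagonal operator $J(t)$ on $\ell^2(I)$ with
\begin{equation}
J_{nn}=\dot\xi_n,\qquad J_{n,n+1}=\alpha_n .
\label{J}
\end{equation}
In these variables Eq.~(\ref{TL}) reads $\ddot\xi_n=2\alpha_{n-1}^2-2\alpha_n^2$.
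We write $\|\cdot\|$ for the operator norm. Throughout this section, $C$ and the
constants in $O(\cdot)$ are absolute. In particular, they do not depend on $I$,
$n$, $x$ or $t$.

\begin{theorem}
\label{thm}
There is $\eps_0>0$ with the following property. Let $0<\eps\le\eps_0$, and let
the real numbers $x_n,v_n$ $(n\in I)$ satisfy
\begin{equation}
x_{n+1}-x_n\ge\ln(1/\eps),\qquad |v_n|\le\eps .
\label{data}
\end{equation}
Then there are a real-analytic solution $u$ of Eq.~(\ref{GP}) on $\mathbb R^2$,
with $|u|\le1$, and $C^2$ trajectories with $\xi_n(0)=x_n$, $\dot\xi_n(0)=v_n$,
such that the following hold for all $x,t,t'\in\mathbb R$ and $n\in I$.

\textup{(a)} The solution is a DS chain. Namely, $|\dot\xi_n|+\alpha_n\le C\eps$,
\begin{equation}
|u|^2=1-\sum_{m\in I}\sech^2(x-\xi_m)+O(\eps^2),
\label{density}
\end{equation}
and $u=e^{i\chi_n(t)}\tanh(x-\xi_n)+O(\eps)$ for $|x-\xi_n|\le\frac12$, with
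$\chi_n(t)$ real.

\textup{(b)} The centers obey
\begin{equation}
\ddot\xi_n=2\alpha_{n-1}^2\,(1+r_{n-1}h_{n-1})
          -2\alpha_n^2\,(1+r_nh_{n+1})+O(\eps^4).
\label{force}
\end{equation}
In particular, Eq.~(\ref{TL}) holds up to $O(\eps^4\ln(1/\eps))$.

\textup{(c)} There is an orthogonal operator $U=U(t,t')$ on $\ell^2(I)$ with
\begin{equation}
\|U^{T}J(t')\,U-J(t)\|\le C\eps^3\ln(1/\eps).
\label{iso}
\end{equation}

\textup{(d)} Suppose that $I=\mathbb Z$, $x_{n+1}-x_n\le1/\eps$, $x_{n+N}=x_n+L$
and $v_{n+N}=v_n$ for all $n$. Then $\xi_{n+N}=\xi_n+L$ and
$u(x+L,t)=e^{i\chi}u(x,t)$ for a real constant $\chi$. If, in addition, $N$ is
even, $x_{-n}=-x_n$ and $v_{-n}=-v_n$, then $u(0,t)=u(L/2,t)=0$.
\end{theorem}

The logarithm in (b) cannot be removed. Take $I=\mathbb Z$, $x_n=n\ln(1/\eps)$,
$v_1=\eps$, and $v_n=0$ otherwise. The Toda force then vanishes at $t=0$, while
Eq.~(\ref{force}) gives $\ddot\xi_0(0)=-8\eps^4\ln(1/\eps)+O(\eps^4)$. Note also
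that (c) does not follow from (b), since integrating the residual gives a bound
that grows linearly in $|t-t'|$.

\subsection{Finite dark soliton chains}

Let $\Phi$ be a real symmetric $N\times N$ matrix, and set
\[
S=e^{\Phi},\qquad K=\sech\Phi,\qquad V=K\tanh\Phi,\qquad
\theta=\arcsin(\tanh\Phi).
\]
Let $M_0$ be a positive definite matrix such that $SM_0+M_0S=2b_0b_0^T$ for some
vector $b_0$. Define
\begin{equation}
M(x,t)=e^{xK-tV}M_0\,e^{xK-tV},\qquad b(x,t)=e^{xK-tV}b_0 ,
\label{flow}
\end{equation}
so that $SM+MS=2bb^T$ everywhere. Let $\varphi_j$ be the eigenvalues of $\Phi$.
In an eigenbasis of $\Phi$ with suitable signs,
\[
M_{jk}=\sqrt{M_{jj}M_{kk}}\,\sech\frac{\varphi_j-\varphi_k}{2},\qquad
M_{jj}=c_j\,e^{2(x-t\tanh\varphi_j)\sech\varphi_j},\quad c_j>0 .
\]
The $\varphi_j$ are distinct because $M>0$. The classical $N$-DS formula
\cite{ZS,FT} states that, for such a matrix,
\begin{equation}
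u=\frac{\det(1-e^{2i\theta}M)}{F},\qquad F=\det(1+M),
\label{Nsol}
\end{equation}
solves Eq.~(\ref{GP}), and that $|u|^2=1-\partial_x^2\ln F$. The continuity
equation, integrated from $x=-\infty$, then gives
${\rm Im}(\bar uu_x)=\partial_x\partial_t\ln F$.

We work instead in an orthonormal eigenbasis $e_n(x,t)$ of $M$, with
$Me_n=e^{2\eta_n}e_n$. \emph{From now on, entries of functions of $\Phi$ refer to
this moving basis.} Put $s_n=S_{nn}$. The relation $SM+MS=2bb^T$ gives
$\langle e_n,b\rangle^2=s_ne^{2\eta_n}>0$. Choosing the signs so that
$\langle e_n,b\rangle>0$, we get the Ruijsenaars-Schneider form
\begin{equation}
S_{mn}=\sqrt{s_ms_n}\,\sech(\eta_m-\eta_n).
\label{S}
\end{equation}
Since $S>0$, the $\eta_n$ are distinct. We order them as
$\eta_1>\dots>\eta_N$, and then $\eta_n$ and $e_n$ are smooth. Conversely, any
distinct $\eta_n$ and positive $s_n$ define an admissible pair through
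Eq.~(\ref{S}) and $M_0={\rm diag}(e^{2\eta_n})$. Indeed, $S>0$ because $\sech$ has
a positive Fourier transform.

Let a prime denote the derivative $c\,\partial_x+d\,\partial_t$ with constant
$c,d$, and put $A=cK-dV$. Then $M'=AM+MA$, and first-order perturbation theory
gives
\begin{equation}
\eta_n'=A_{nn},\qquad e_n'=\sum_mB_{mn}e_m,\qquad
B_{mn}=A_{mn}\coth(\eta_n-\eta_m),\quad B_{nn}=0 .
\label{evol}
\end{equation}
The matrix of any function $Y$ of $\Phi$ thus obeys $Y'=YB-BY$. In particular,
\begin{equation}
Y_{nn}'=2\sum_{m\ne n}A_{mn}Y_{mn}\coth(\eta_n-\eta_m).
\label{evol2}
\end{equation}

Since $\partial_x\eta_n=K_{nn}\ge\sech\|\Phi\|>0$, each $\eta_n(\cdot,t)$ has
exactly one zero. We call it the \emph{center} $\xi_n(t)$. Clearly
$\xi_1<\dots<\xi_N$. Differentiate $\eta_n(\xi_n(t),t)=0$ twice, and use
Eq.~(\ref{evol2}) with $Y=A=\dot\xi_nK-V$. This gives the exact laws
\begin{equation}
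\dot\xi_n=\frac{V_{nn}}{K_{nn}},\qquad
\ddot\xi_n=\frac{2}{K_{nn}}\sum_{m\ne n}(V_{mn}-\dot\xi_nK_{mn})^2\coth\eta_m ,
\label{exact}
\end{equation}
with the right sides evaluated at $x=\xi_n(t)$.

Next, $(\ln F)'=\tr A+\sum_nA_{nn}\tanh\eta_n$. Differentiating again and
symmetrizing in $m,n$ gives
$(\ln F)''=\sum_{m,n}A_{mn}^2(1-\tanh\eta_m\tanh\eta_n)$. Hence
\begin{equation}
\begin{aligned}
1-|u|^2&=\sum_{m,n}K_{mn}^2\,(1-\tanh\eta_m\tanh\eta_n),\\
{\rm Im}(\bar uu_x)&=-\sum_{m,n}K_{mn}V_{mn}\,(1-\tanh\eta_m\tanh\eta_n).
\end{aligned}
\label{hydro}
\end{equation}
In particular $|u|\le1$.

\subsection{Validation of the Toda reduction, uniformly in $N$}

In this subsection $\|\Phi\|\le\delta$ with $0<\delta\le\delta_0$, where
$\delta_0$ is a small absolute constant. We put
\[
\ell=\ln(1/\delta),\qquad T=S-1,\qquad a_n=e^{\eta_{n+1}-\eta_n},
\]
and use the two submultiplicative norms
\[
|Y|_1=\sup_m\sum_n4^{|m-n|}|Y_{mn}|,\qquad
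|Y|_2=\sup_m\sum_ne^{|\eta_m-\eta_n|/2}|Y_{mn}| .
\]
By Schur's test, both dominate $\|Y\|$ when $Y^T=\pm Y$. Since $\|\Phi\|$ does not
depend on $(x,t)$, the estimates below hold on the whole plane.

\begin{lemma}
\label{lem:local}
We have
\begin{equation}
|s_n-1|\le2\delta,\qquad a_n\le3\delta .
\label{apriori}
\end{equation}
If $f$ is a fixed analytic function with a zero of order $k\ge1$ at the origin,
then, for $\delta_0$ small,
\begin{equation}
|f(\Phi)|_1\le C_f\,\delta^k,\qquad |f(\Phi)|_2\le C_f\,\delta^{k/2}.
\label{calc}
\end{equation}
Moreover, up to $O(\delta^3)$ in $|\cdot|_1$, the matrix $\Phi$ is tridiagonal with
off-diagonal entries $2a_n$.
\end{lemma}

\begin{proof}
Every entry of $T$ is bounded by $\|T\|\le2\delta$. Together with Eq.~(\ref{S})
and $a_n\le\sech(\eta_n-\eta_{n+1})$, this gives Eq.~(\ref{apriori}). For $m\ne n$
we then have $|T_{mn}|\le3e^{-|\eta_m-\eta_n|}$ and
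$e^{-|\eta_m-\eta_n|}\le(3\delta)^{|m-n|}$. Thus $|T|_1\le C\delta$ and
$|T|_2\le C\delta^{1/2}$. Expanding $f(\ln(1+T))$ in powers of $T$ proves
Eq.~(\ref{calc}).

Up to $O(\delta^3)$ in $|\cdot|_1$, we have $\Phi=T-T^2/2$, and both $T$ and $T^2$
are pentadiagonal. To the same accuracy, with $t_n=T_{nn}+T_{n+1,n+1}$,
\[
T_{n,n+1}=2a_n+a_nt_n,\quad (T^2)_{n,n+1}=2a_nt_n,\quad
T_{n,n+2}=2a_na_{n+1},\quad (T^2)_{n,n+2}=4a_na_{n+1}.
\]
The off-diagonal terms of order $\delta^2$ cancel in $T-T^2/2$.
\end{proof}

Only finitely many functions $f$ occur below, so the constants remain absolute.

\begin{lemma}
\label{lem:force}
We have $|\dot\xi_n|\le C\delta$ and $r_n\ge\ell-\ln3$. At $x=\xi_n$,
\begin{equation}
\Phi_{mn}=J_{mn}+O(\delta^3\ell\,4^{-|m-n|}).
\label{column}
\end{equation}
Equations (\ref{density}) and (\ref{force}) hold with $\delta$ in place of $\eps$.
\end{lemma}

\begin{proof}
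We have $\eta_n=\int_{\xi_n}^xK_{nn}\,dx$ and $1-\delta^2\le K_{nn}\le1$. Therefore
\begin{equation}
a_n\big|_{x=\xi_n}=\exp\Big(-\!\int_{\xi_n}^{\xi_{n+1}}\!K_{n+1,n+1}\,dx\Big),\qquad
a_n\big|_{x=\xi_{n+1}}=\exp\Big(-\!\int_{\xi_n}^{\xi_{n+1}}\!K_{nn}\,dx\Big).
\label{bond}
\end{equation}
Both values lie between $e^{-r_n}$ and $e^{-(1-\delta^2)r_n}$. So
$e^{-r_n}\le3\delta$, and both differ from $e^{-r_n}$ by at most
$\delta^2r_ne^{-(1-\delta^2)r_n}\le C\delta^3\ell$. By Eq.~(\ref{calc}),
$V=\Phi+O(\delta^3)$ and $K=1-\Phi^2/2+O(\delta^4)$ in $|\cdot|_1$. Hence
$\dot\xi_n=\Phi_{nn}+O(\delta^3)$ at $x=\xi_n$, and Lemma~\ref{lem:local} gives
Eq.~(\ref{column}).

At $x=\xi_n$ we have $\coth\eta_{n\mp1}=\pm1+O(\delta^2)$. Equation (\ref{exact})
and Lemma~\ref{lem:local} thus yield
\[
\ddot\xi_n=\big(8a_{n-1}^2-8a_n^2\big)\big|_{x=\xi_n}+O(\delta^4).
\]
By Eq.~(\ref{column}), $1-K_{mm}=h_m/2+O(\delta^4\ell)$ at $x=\xi_m$. By
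Eq.~(\ref{evol2}), $\partial_xK_{mm}=O(\delta^4)$. If $r_n\le3\ell$,
Eq.~(\ref{bond}) therefore gives
\[
8a_n^2\big|_{x=\xi_n}=2\alpha_n^2\exp\big[r_nh_{n+1}+O(\delta^4\ell^2)\big]
=2\alpha_n^2(1+r_nh_{n+1})+O(\delta^5).
\]
If $r_n>3\ell$, the first and last expressions are both $O(\delta^5)$. The bond
$n-1$ is treated in the same way, with the second formula in Eq.~(\ref{bond}).
This proves Eq.~(\ref{force}). The correction terms there are $O(\delta^4\ell)$,
since $r_n\alpha_n^2\le C\delta^2\ell$.

In the first line of Eq.~(\ref{hydro}), the $n$th diagonal term equals
$\sech^2(x-\xi_n)+O(\delta^2e^{-|x-\xi_n|})$, and these errors sum to
$O(\delta^2)$. For $m\ne n$ we have $K_{mn}^2\le C\delta^416^{-|m-n|}$. The factor
$1-\tanh\eta_m\tanh\eta_n$ is at most $2$. It is at most
$2e^{-2|\eta_m|}+2e^{-2|\eta_n|}$ when $\eta_m\eta_n\ge0$. As the sequence
$\eta_n$ changes sign at most once, the off-diagonal terms sum to $O(\delta^4)$.
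This proves Eq.~(\ref{density}).
\end{proof}

Equation (\ref{column}) identifies each column of $J$ with a column of $\Phi$, but
in a different basis for each $n$. Along a long chain these bases need not stay
close to one another. We therefore take just one vector from each of them,
\[
\hat e_n(t)=e_n(\xi_n(t),t),
\]
and show that these vectors are almost orthonormal. Let $E(t)$ be the square matrix
whose columns are the $\hat e_n(t)$.

\begin{lemma}
\label{lem:lax}
For all $t,t'$,
\begin{equation}
|\langle\hat e_m(t'),\hat e_n(t)\rangle|\le
\exp\big(|t-t'|-\tfrac13|\xi_m(t')-\xi_n(t)|\big).
\label{overlap}
\end{equation}
There is an orthogonal matrix $U(t)$ with
\begin{equation}
\|U(t)-E(t)\|\le C\delta^2\ell,\qquad
\|U(t)^T\Phi\,U(t)-J(t)\|\le C\delta^3\ell .
\label{conj}
\end{equation}
\end{lemma}

\begin{proof}
For a fixed vector $\psi$ and a fixed number $y$, let
\[
w(x,t)=\max_k|\langle e_k,\psi\rangle|\,e^{|x-\eta_k-y|/2}.
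\]
By Eq.~(\ref{evol}) and the triangle inequality in the exponent, the logarithmic
rate of change of $w$ is at most $|B|_2+\frac12\max_k|(x-\eta_k)'|$. By
Eq.~(\ref{calc}), this rate is at most $C\delta\le\frac16$ in the $x$ direction and
$C\delta^{1/2}\le1$ in the $t$ direction. Take $y=\xi_n(t)$, and let $\psi$ be
$\hat e_n(t)$ or $\Phi\hat e_n(t)$. Then $w\le1$ at $(\xi_n(t),t)$. Moving to
$(\xi_m(t'),t')$, where $\eta_m=0$, proves Eq.~(\ref{overlap}). It also proves the
same bound for $\langle\hat e_m(t'),\Phi\hat e_n(t)\rangle$.

Now fix $t$, and put $G=E^TE$, $H=E^T\Phi E$ and $d_{mn}=|\xi_m-\xi_n|$. Since
$\|\partial_xe_m\|\le C\delta^2$, we have
$\|\hat e_m-e_m(\xi_n,t)\|\le C\delta^2d_{mn}$. With Eq.~(\ref{column}) this gives
\[
|(G-1)_{mn}|\le C\delta^2d_{mn},\qquad
|(H-J)_{mn}|\le C\delta^3(\ell+d_{mn}).
\]
We use these bounds when $d_{mn}\le12\ell$. Since $r_k\ge\ell/2$, this concerns at
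most $49$ entries in each row. The remaining entries of $G$, $H$ and $J$ are at
most $2e^{-d_{mn}/3}$, and they sum to $O(\delta^4)$ in each row. Schur's test gives
$\|G-1\|\le C\delta^2\ell$ and $\|H-J\|\le C\delta^3\ell$. The matrix $U=EG^{-1/2}$
is orthogonal, and Eq.~(\ref{conj}) follows because $\|\Phi\|\le\delta$.
\end{proof}

It remains to control the complex field itself.

\begin{lemma}
\label{lem:profile}
Fix real $(x,t)$, and let $n$ minimize $|\eta_n(x,t)|$. There is a real $\chi$ such
that $u(x+z,t+\tau)$ is holomorphic for complex $|z|\le\frac12$, $|\tau|\le1$, and
\[
u(x+z,t+\tau)=e^{i\chi}\tanh(\eta_n(x,t)+z)+O(\delta).
\]
\end{lemma}

\begin{proof}
Put $R=M(1+M)^{-1}$ at $(x,t)$, and $\mathcal D(Y)=\det(1-R+e^YR)$. By
Eqs.~(\ref{flow}) and (\ref{Nsol}),
\[
u(x+z,t+\tau)=\frac{\mathcal D(Y_0+i\pi+2i\theta)}{\mathcal D(Y_0)},\qquad
Y_0=2zK-2\tau V .
\]
Both arguments have the form $Y=\zeta+Z$, where $\zeta$ is $2z+i\pi$ or $2z$, and
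$|Z|_1\le C\delta$. Let $P$ project onto the span of the $e_m$ with $m<n$, and put
$\rho=R_{nn}$. For $m\ne n$, the number $\eta_m$ has the sign of $n-m$, and
$2|\eta_m|\ge|\eta_m-\eta_n|$. Hence $R-P=\rho\,e_ne_n^T+O(\delta)$ in trace norm.

The matrix $Q=1-P+e^YP$ is within $O(\delta)$ of $1-P+e^\zeta P$ in operator norm,
so it has a bounded inverse. We have $1-R+e^YR=Q(1+X)$, where
\[
X=Q^{-1}(e^Y-1)(R-P)=(e^\zeta-1)\rho\,e_ne_n^T+O(\delta)
\]
in trace norm. The function $\det(1+X)$ is Lipschitz on trace-norm balls, with a
constant independent of the dimension \cite{Simon}. So
$\det(1+X)=1-\rho+e^\zeta\rho+O(\delta)$.

The matrix $Q$ is block triangular, so $\det Q$ is the determinant of $Pe^YP$ on the
range of $P$. On that range, for $0\le s\le1$,
\[
\frac{d}{ds}\ln\det(Pe^{sZ}P)=\tr PZ+
\tr\big[(Pe^{sZ}P)^{-1}Pe^{sZ}(1-P)ZP\big].
\]
The trace norm of $(1-P)ZP$ is at most $\sum_{k<n\le m}|Z_{mk}|\le C\delta$.
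Therefore
\[
\mathcal D(Y)=e^{\tr PY}\big[1-\rho+e^\zeta\rho+O(\delta)\big].
\]
For $\zeta=2z$ we have ${\rm Re}(1-\rho+e^\zeta\rho)\ge e^{-1}\cos1$, so
$\mathcal D(Y_0)\ne0$. In the quotient, the exponentials leave the constant phase
$e^{i\tr P(\pi+2\theta)}$. The brackets give $-\tanh(\eta_n+z)+O(\delta)$.
\end{proof}

\subsection{Prescribed data and infinite chains}

The parameters $(\eta_n,s_n)$ are given at a single point, whereas the data
(\ref{data}) are imposed at $N$ different points. We connect the two by a degree
argument.

\begin{lemma}
\label{lem:inverse}
If $I$ is finite, $\eps_0$ is small and Eq.~(\ref{data}) holds, there is a solution
(\ref{Nsol}) with $\xi_n(0)=x_n$, $\dot\xi_n(0)=v_n$ and $\|\Phi\|\le10\eps$.
\end{lemma}

\begin{proof}
Let $\Omega\subset\mathbb R^{2N}$ be the open set of values $(\eta,s)$ at $x=t=0$
with $\eta_1>\dots>\eta_N$, $s_n>0$ and $\|\Phi\|<\delta_0$. For $\sigma\in[0,1]$,
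use Eq.~(\ref{flow}) at $t=0$ with $K$ replaced by $K_\sigma=1+\sigma(K-1)$. Let
$\xi_n^\sigma$ be the zero of $\eta_n$, and let
\[
v_n^\sigma=\big[\sigma V_{nn}/K_{nn}+(1-\sigma)(s_n-1)\big]_{x=\xi_n^\sigma}.
\]
This defines a continuous homotopy
$\Psi_\sigma:(\eta,s)\mapsto(\xi^\sigma,v^\sigma)$. We must solve
$\Psi_1=(x_n,v_n)_n$.

Suppose that $\Psi_\sigma(\eta,s)=(x_n,v_n)_n$, and put $\delta=\|\Phi\|$, which we
may assume positive. The matrix $K_\sigma$ is a function of $\Phi$ with
\[
1-\delta^2\le K_\sigma\le1,\qquad |K_\sigma-1|_1\le C\delta^2,\qquad
|K_\sigma-1|_2\le C\delta .
\]
These are the only properties of the $x$ flow used to prove Eqs.~(\ref{column}) and
(\ref{conj}). The diagonal relation is now $v_n^\sigma=\Phi_{nn}+O(\delta^2)$ at
$x=\xi_n^\sigma$. Thus $\|U^T\Phi U-J\|\le C\delta^2$ for some orthogonal $U$, where
$J$ is built from $(x_n,v_n)$. Since $\|J\|\le5\eps$, we get
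$\delta\le5\eps+C\delta^2$. Choosing $C\delta_0\le\frac12$ and $10\eps_0<\delta_0$
gives $\delta\le10\eps<\delta_0$.

Also $|\eta_n(0,0)|\le|x_n|$, and Eq.~(\ref{apriori}) holds. So the preimages of the
data, for all $\sigma$, lie in one compact subset of $\Omega$. The Brouwer degree is
therefore independent of $\sigma$. At $\sigma=0$ we have $M=e^{2x}M_0$ and
$\Psi_0(\eta,s)=(-\eta,s-1)$. The unique preimage $\eta_n=-x_n$, $s_n=1+v_n$ has
$\|S-1\|\le C\eps$ by Schur's test, so it lies in $\Omega$. The degree is $\pm1$, and
a solution exists at $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}\textup{(a)--(c)}]
For finite $I$, combine Lemmas~\ref{lem:force}--\ref{lem:inverse} with
$\delta=10\eps$. In (c), take $U(t,t')=U(t')U(t)^{-1}$ read as a change of
orthonormal bases, that is, the matrix $U(t')^TU(t)$.

For infinite $I$, exhaust $I$ by finite intervals and apply
Lemma~\ref{lem:inverse} to the restricted data. By Lemma~\ref{lem:profile}, the
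resulting solutions are holomorphic and uniformly bounded on a fixed complex
neighborhood of $\mathbb R^2$. By Montel's theorem, a subsequence converges locally
uniformly, with all derivatives, to a real-analytic solution $u$. The functions
$\eta_n,s_n$ have uniformly bounded gradients by Eqs.~(\ref{evol}) and
(\ref{evol2}). Moreover $\eta_n(x_n,0)=0$ and $s_n$ is bounded. Along a further
subsequence they converge locally uniformly for every $n$.

The limits satisfy Eq.~(\ref{apriori}). So Eq.~(\ref{S}) defines an operator on
$\ell^2(I)$, and power series in $T$ define $\Phi$, $K$ and $V$. By the exponential
bounds in Lemma~\ref{lem:local} and dominated convergence, each entry of these
matrices converges locally uniformly. The same holds for the right sides of
Eqs.~(\ref{evol2}), (\ref{exact}) and (\ref{hydro}); for the last one, use the
summable bounds in the proof of Lemma~\ref{lem:force}. Hence these equations and
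$\eta_n'=A_{nn}$ hold in the limit, and each $\xi_n$ converges locally in $C^2$.
Parts (a) and (b) follow.

For (c), fix $t,t'$ and consider $W=E(t')^TE(t)$ for the finite chains. By
Eq.~(\ref{conj}),
\begin{equation}
\|W^TW-1\|+\|WW^T-1\|\le C\delta^2\ell,\qquad
\|J(t')W-WJ(t)\|\le C\delta^3\ell .
\label{W}
\end{equation}
By Eq.~(\ref{overlap}) and Lemma~\ref{lem:force},
$|W_{mn}|\le e^{2|t-t'|-|m-n|}$. Along a subsequence, $W$ and $W^T$ (extended by
zero) therefore converge strongly on $\ell^2(I)$. So do $J(t)$ and $J(t')$. The
limit satisfies Eq.~(\ref{W}). It is thus invertible, and $U=W(W^TW)^{-1/2}$ is an
orthogonal operator satisfying Eq.~(\ref{iso}).
\end{proof}

\subsection{Periodic chains}

Call $(u,\eta_n,s_n)_{n\in\mathbb Z}$ a \emph{limit chain} if it is a locally
uniform limit of finite chains with $\|\Phi\|\le\delta=10\eps$.

\begin{lemma}
\label{lem:unique}
Let $\eps_0$ be small. Two limit chains with the same initial positions $x_n$ and
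velocities $v_n$, where $x_{n+1}-x_n\le1/\eps$, have the same $\eta_n$ and $s_n$.
Their fields differ by a constant phase.
\end{lemma}

\begin{proof}
Mark the second chain by tildes, and put
$\Delta_m=|\eta_m-\tilde\eta_m|+\delta^{-1}|s_m-\tilde s_m|$. Fix $n$, and suppose
that $\Delta_m\le4^{|m-n|}\Delta$ for all $m$ at some point $(x,t)$. By
Eqs.~(\ref{S}) and (\ref{apriori}), row $m$ of $T-\tilde T$ has $\ell^1$ norm at most
$C\delta\,4^{|m-n|}\Delta$. The identity
\[
T^k-\tilde T^k=\sum_{j<k}T^j(T-\tilde T)\tilde T^{k-1-j}
\]
then shows that row $n$ of $T^k-\tilde T^k$ has $\ell^1$ norm at most
$(C\delta)^k\Delta$. Using $\eta_n'=A_{nn}$, and Eq.~(\ref{evol2}) with $Y=S$, we
obtain
\begin{equation}
|\partial_x\Delta_n|\le C\delta^2\Delta,\qquad
|\partial_t\Delta_n|\le C\delta\Delta
\label{lip}
\end{equation}
for one-sided derivatives. In addition, the values of $V_{nn}/K_{nn}-T_{nn}$ for the
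two chains differ by at most $C\delta^2\Delta$. This is because the series for $V-T$
and $K-1$ start with $T^2$.

At $t=0$, let $D=\sup_{n,x}\Delta_n(x,0)\,e^{-\eps|x-x_n|}$. It is finite, since
$\Delta_n\le4+\delta^2|x-x_n|$. As $\eps|x_m-x_n|\le|m-n|$, we may take
$\Delta=De^{\eps|x-x_n|}$ above. At $x=x_n$, both $\eta_n$ and $\tilde\eta_n$ vanish
and the two velocities agree. Hence $\Delta_n(x_n,0)\le C\delta D$. Integrating
Eq.~(\ref{lip}) from $x_n$ gives
\[
D\le C(\delta+\delta^2/\eps)D\le C\eps D ,
\]
so $D=0$. For fixed $x$, the quantity $\sup_n\Delta_n(x,t)$ is locally bounded in
$t$. It vanishes by Eq.~(\ref{lip}) and Gronwall's inequality.

By Eq.~(\ref{hydro}), $u$ and $\tilde u$ have the same density and current. On a disk
where $u\ne0$, we thus have $\tilde u=e^{i\chi}u$ with $\chi_x=0$. Equation
(\ref{GP}) forces $\chi_t=0$. Analyticity extends the identity to $\mathbb R^2$.
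\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm}\textup{(d)}]
Shifting $x$ by $L$ and $n$ by $N$ gives a limit chain with the same data.
Lemma~\ref{lem:unique} proves the first claim.

The pair $(-\Phi,M_0^{-1})$ is admissible, with vector $S^{-1}M_0^{-1}b_0$, and its
matrix (\ref{flow}) is $M(-x,t)^{-1}$. It produces $u(-x,t)$ up to a constant phase.
So reflections of limit chains are limit chains. For symmetric data,
Lemma~\ref{lem:unique} gives $u(-x,t)=\pm u(x,t)$. The profile in (a) near $x_0=0$
selects the minus sign. The same argument applies about $x_{N/2}=L/2$.
\end{proof}

\section{Toda lattice solitons}
\label{sec:TL}

\subsection{Preliminaries}

We recall some standard facts \cite{Toda,Flaschka,Teschl}. Equation (\ref{TL}) gives
$\dot J=[B_0,J]$, where $B_0$ is the antisymmetric tridiagonal operator with
$(B_0)_{n+1,n}=\alpha_n$. For bounded $J(0)$ the solution is global, and $J(t)$ is
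orthogonally equivalent to $J(0)$.

Consider a background spacing $\bar r$, and put $\gamma=2e^{-\bar r}$ and
$\cJ=J/\gamma$. The equidistant chain at rest has spectrum $[-2,2]$. The Toda
soliton
\[
\alpha_n^2=\gamma^2\big[1+\sinh^2\!\kappa\,
\sech^2(\kappa n\mp2\gamma t\sinh\kappa)\big]
\]
adds one simple eigenvalue $\pm2\cosh\kappa$ of $\cJ$, which determines its amplitude
and direction. A $p$-soliton solution adds $p$ such eigenvalues.

The scaling $y_n(t)\mapsto y_n(\lambda t)+n\ln(1/\lambda)$ preserves Eq.~(\ref{TL})
and multiplies $J$ by $\lambda$. So every Toda solution with bounded $J$ can be brought
into the range (\ref{data}). It is then followed by an exact GP solution along the
entire chain.

\begin{corollary}
\label{cor:shadow}
In Theorem~\ref{thm}, fix any $t_0$. Let $y_n$ solve Eq.~(\ref{TL}) with the same
positions and velocities as $\xi_n$ at $t_0$. Then
\[
\sup_n\big(|\xi_n-y_n|+\eps^{-1}|\dot\xi_n-\dot y_n|\big)
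\le C\eps^2\ln(1/\eps)\,e^{C\eps|t-t_0|}.
\]
\end{corollary}

\begin{proof}
For both chains, the velocities and the $\alpha_n$ are $O(\eps)$ at all times. So the
left side, call it $\Delta(t)$, is locally bounded, and the two Toda forces differ by
at most $C\eps^2\Delta$. By Theorem~\ref{thm}(b),
\[
\Delta(t)\le C\eps\,\Big|\int_{t_0}^t\Delta\,dt\Big|
+C\eps^3\ln(1/\eps)\,|t-t_0| .
\]
Now apply Gronwall's inequality.
\end{proof}

The natural time scale of the lattice is $1/\eps$. The error stays below $\eps$ for
times of order $\eps^{-1}\ln(1/\eps)$. The next two results have no time limit.

\subsection{Hypersolitons: collisions and disorder}

Fix the scaled Lax operator $\cJ_*$ of a Toda $p$-soliton on $\mathbb Z$, with
eigenvalues $\lambda_1^*>\dots>\lambda_p^*$. Let $g>0$ be the smallest distance
between two of them, or between one of them and $[-2,2]$. Fix $\mu<g/2$, and
consider any initial positions and velocities with
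\begin{equation}
\|\cJ(0)-\cJ_*\|\le\mu .
\label{disorder}
\end{equation}
By Schur's test, this allows every velocity and every gap to be perturbed, with no
decay in $n$. The perturbation need not be small: for one hypersoliton, $\mu$ may be
any number below $\cosh\kappa-1$. Theorem~\ref{thm} applies with
$\eps=(\|\cJ_*\|+\mu)\gamma$. In this subsection, constants may depend on $\cJ_*$ and
$\mu$.

\begin{corollary}
\label{cor:hyper}
Let $\gamma$ be small and let Eq.~(\ref{disorder}) hold. The GP solution of
Theorem~\ref{thm} has the following properties for all $t\in\mathbb R$.

\textup{(i)} The spectrum of $\cJ(t)$ outside $[-2-g/2,\,2+g/2]$ consists of exactly
$p$ simple eigenvalues $\lambda_1(t)>\dots>\lambda_p(t)$, and
\[
|\lambda_j(t)-\lambda_j(0)|\le C\gamma^2\ln(1/\gamma).
\]

\textup{(ii)} For each of the corresponding unit eigenvectors $\psi$, the probability
distribution $\psi_n^2$ on $\mathbb Z$ has standard deviation at most $C$.

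\textup{(iii)} Suppose that $\lambda_1^*>2$, and let $\psi$ belong to $\lambda_1(t)$.
The position $X(t)=\sum_n\xi_n\psi_n^2$ of this hypersoliton satisfies
\[
X(t')-X(t)\ge\gamma\big[\lambda_1(0)-C\gamma^2\ln^2(1/\gamma)\big](t'-t)
\qquad\text{for } t'>t .
\]
\end{corollary}

\begin{proof}
By Eq.~(\ref{iso}), $\cJ(t)$ is orthogonally equivalent to an operator within
$C\gamma^2\ln(1/\gamma)$ of $\cJ(0)$. A self-adjoint perturbation moves the spectrum
by at most its norm. It preserves the ranks of spectral projections as long as the
gaps stay open. This proves (i). It also shows that each $\lambda_j(t)$ lies at
distance at least $g'=(g-2\mu)/2$ from the rest of the spectrum.

Let $f$ be multiplication by a bounded sequence $f_n$, and let
$\bar f=\langle\psi,f\psi\rangle$. The vector $(f-\bar f)\psi$ is orthogonal to
$\psi$, and $(\cJ-\lambda_j)(f-\bar f)\psi=[\cJ,f]\psi$. Hence
\begin{equation}
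\|(f-\bar f)\psi\|\le\frac{2}{\gamma g'}\sup_n\alpha_n|f_{n+1}-f_n| .
\label{var}
\end{equation}
The square of the left side is $\frac12\sum_{m,n}(f_m-f_n)^2\psi_m^2\psi_n^2$. Apply
Eq.~(\ref{var}) to truncations of $f_n=n$, and use Fatou's lemma. This gives (ii).
With $f_n=\xi_n$ the bound is $C\ln(1/\gamma)$, so $X$ is well defined.

By Theorem~\ref{thm}(b), $\dot J=[B_0,J]+O(\gamma^4\ln(1/\gamma))$ in operator norm.
The derivative exists in norm because $Y'=YB-BY$ and Lemma~\ref{lem:local} make the
right sides of Eq.~(\ref{exact}) Lipschitz in $t$, uniformly in $n$. It follows that
$\dot\psi=B_0\psi+\phi$, where $\phi\perp\psi$ and
$\|\phi\|\le C\gamma^3\ln(1/\gamma)$. Let $f$ be a smooth bounded function with
$0\le f'\le1$. Equation (\ref{var}) bounds the contribution of $\phi$, and we get
\[
\frac{d}{dt}\sum_nf(\xi_n)\psi_n^2=\sum_nf'(\xi_n)\dot\xi_n\psi_n^2
+2\sum_n\big[f(\xi_{n+1})-f(\xi_n)\big]\alpha_n\psi_n\psi_{n+1}
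+O\big(\gamma^3\ln^2(1/\gamma)\big).
\]
Integrate in time and let $f$ tend to the identity. By dominated convergence, the
two sums become
\[
\sum_n\dot\xi_n\psi_n^2+2\sum_nr_n\alpha_n\psi_n\psi_{n+1}.
\]
Since $\lambda_1(t)$ is simple and is the top of the spectrum, and $\alpha_n>0$, we
may take $\psi_n\ge0$. As $r_n\ge1$, the last expression is at least
$\langle\psi,J\psi\rangle=\gamma\lambda_1(t)$. Together with (i), this proves (iii).
\end{proof}

Thus neither collisions nor the disorder can drain a hypersoliton, as measured by its
eigenvalue, however long one waits. Its eigenvector remains concentrated on a bounded
number of DSs. The strongest right-moving hypersoliton is never pinned or turned back.

\subsection{Rings and a Newton's cradle in a box}

The simulations of hypersolitons in Ref.~\cite{MNC} use a ring, which is the setting of
Theorem~\ref{thm}(d). A Galilean boost of velocity $-\chi/L$ removes the phase twist
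$e^{i\chi}$, and only adds a common drift to the centers. On a ring we can control the
shape of the wave for all times.

Let $\cJ_*$ be an $N$-periodic Jacobi operator, that is, a symmetric tridiagonal
operator with positive off-diagonal entries. Let $\mathcal T$ be the set of
$N$-periodic Jacobi operators with the same spectrum. It is a torus whose dimension is
the number of open spectral gaps, and the Toda flow on it is linear \cite{Teschl}.
With one open gap, $\mathcal T$ is the orbit of Toda's cnoidal travelling wave, which
is the periodic form of a hypersoliton.

\begin{corollary}
\label{cor:ring}
For every $\beta>0$ there are $\mu,\gamma_0>0$, depending on $\cJ_*$ and $\beta$, with
the following property. If $\gamma\le\gamma_0$, and $\cJ(0)$ is $N$-periodic with
$\|\cJ(0)-\cJ_*\|\le\mu$, then the GP solution of Theorem~\ref{thm} satisfies
\[
\sup_{t\in\mathbb R}{\rm dist}\big(\cJ(t),\mathcal T\big)\le\beta .
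\]
\end{corollary}

\begin{proof}
Take $\eps=(\|\cJ_*\|+1)\gamma$. For small $\mu$, the initial gaps are
$\ln(1/\gamma)+O(1)$. So Theorem~\ref{thm}(d) applies, and $\cJ(t)$ is $N$-periodic.
The product of its off-diagonal entries over one period is $(2/\gamma)^Ne^{-L}$, which
does not depend on $t$.

If the claim fails, there are $\mu_k,\gamma_k\to0$, solutions, and times $t_k$ with
${\rm dist}(\cJ_k(t_k),\mathcal T)>\beta$. These operators are bounded and
$N$-periodic, so a subsequence converges in norm. The limit has the same off-diagonal
product as $\cJ_*$, so its off-diagonal entries are positive. By Eq.~(\ref{iso}), it has
the same spectrum as $\cJ_*$. It therefore belongs to $\mathcal T$, a contradiction.
\end{proof}

With one open gap, this is orbital stability of the hypersoliton on a ring under
perturbations of the DS positions and velocities. With more gaps it covers interacting
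waves, which collide indefinitely often.

For the symmetric data of Theorem~\ref{thm}(d), $u$ solves the GP equation on $[0,L/2]$
between two hard walls. A pulse in this box corresponds to a pulse and its mirror image
on the ring. Corollary~\ref{cor:ring} then applies to a version of Newton's cradle in
which walls return the pulse: the chain stays near the corresponding Toda torus forever.

\section{Conclusions and outlook}
\label{sec:conclu}

We have shown that every sufficiently slow and dilute arrangement of DSs, finite or
infinite, is realized by an exact GP solution. Its centers obey the Toda equations with
a residual of sharp order $\eps^4\ln(1/\eps)$, uniformly in time and along the chain.
The Toda spectrum is conserved for all times up to $O(\eps^3\ln(1/\eps))$. This gives a
proof, with no limit on time, of the robustness of hypersolitons under collisions and
lattice disorder that was observed in Ref.~\cite{MNC}.

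The scope of these statements is as follows. Our solutions are multi-solitons or limits
of them, so the perturbations we allow change the DS positions and velocities but add no
sound waves. Individual Toda trajectories are tracked only on the time scale of
Corollary~\ref{cor:shadow}. On the infinite disordered chain, the all-time statements
concern the eigenvalue, localization and motion of a hypersoliton, and not its pointwise
shape. We have not computed $\eps_0$. Finally, the proofs use the integrability of
Eq.~(\ref{GP}), so they do not cover the cradle in a parabolic trap studied in
Ref.~\cite{MNC}. Including sound and a weak trap, with bounds that remain uniform in the
number of solitons, is the natural next problem.

\end{document}
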